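# Boundedness of generalized semi-log canonical models in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filipazzi proved that generalized semi-log canonical surfaces $(X,B+M)$ are bounded if $K_X+B+M$ is ample of fixed volume and the Cartier index of $M$ is bounded. We prove this in every dimension, and we need the index bound only along the non-klt locus of $(X,B)$. This weaker condition is also necessary.

## 1. Introduction

We work over $\mathbb C$. Let $(X,B)$ be a projective semi-log canonical (slc) pair, and let $M$ be a $\mathbb Q$-Cartier $\mathbb Q$-divisor with no component in the singular locus. Suppose we are given a resolution $f:W\to X$ of the normalization and a nef $\mathbb Q$-divisor $M_W$ such that $E=f^*M-M_W$ is exceptional. Then $E\ge0$ by the negativity lemma. The generalized pair $(X,B+M)$ is *generalized slc* if
$$a(P,X,B)\ge \operatorname{ord}_P E\quad\text{for every prime divisor }P\text{ over }X.\tag{1.1}$$
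Here $a$ is the log discrepancy on the normalization, with the conductor included in the boundary.

Fix positive integers $d,p$, a DCC set $\Phi\subset[0,1]\cap\mathbb Q$, and $v>0$. Let $\mathcal M(d,\Phi,p,v)$ be the set of such generalized slc pairs for which:

- $\dim X=d$ and the coefficients of $B$ lie in $\Phi$;
- $pM_W$ is Cartier;
- $L:=K_X+B+M$ is ample and $L^d=v$.

A *centre* of $(X,B)$ is the image of an lc centre of the normalization. Components of $X$ do not count as centres. The union of the centres is $\operatorname{Nklt}(X,B)$. It contains the non-normal locus.

**Previous results.**

- For $M=0$, boundedness is due to Alexeev [Ale94] for surfaces and to Hacon–McKernan–Xu [HMX18] in general.
- Filipazzi [Fil18] proved boundedness for $d=2$ when $pM$ is Cartier on $X$. He also proved the DCC for volumes of generalized lc surfaces.
- Birkar [Bir21] proved the DCC for volumes in every dimension, and boundedness for generalized *klt* pairs. He does not need $M$ to be $\mathbb Q$-Cartier.
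- Without the klt assumption, boundedness fails. Birkar–Hacon [BH22] gave examples of dimension three, and Hacon–Jiang [HJ25] of dimension two. These papers also prove boundedness in special cases, including bases of certain log Calabi–Yau fibrations, surfaces with rational singularities, and varieties with ample $K_X$.

To my knowledge, Filipazzi's boundedness theorem was open in every dimension $d\ge3$, even for normal $X$ and a nef Cartier divisor $M$.

**Theorem 1.1.** *There is $n=n(d,\Phi,p,v)$ with the following property. Let $(X,B+M)\in\mathcal M(d,\Phi,p,v)$, and suppose that $pM$ is Cartier in a neighbourhood of $\operatorname{Nklt}(X,B)$. Then $nM$ and $n(K_X+B)$ are Cartier, and $n(K_X+B+M)$ is very ample.*

The divisor $M$ need not be nef on $X$. Taking $M_W=f^*M$ gives the following special case, which for $d=2$ is Filipazzi's theorem.

**Corollary 1.2.** *Consider $d$-dimensional projective slc pairs $(X,B)$ with coefficients in $\Phi$, together with a nef $M$ such that $pM$ is Cartier and $K_X+B+M$ is ample of volume $v$. These form a bounded family.*

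The hypothesis of Theorem 1.1 cannot be weakened.

**Corollary 1.3.** *For a subset of $\mathcal M(d,\Phi,p,v)$, the following are equivalent:*

1. *a fixed multiple of $L$ is very ample on every member;*
2. *a fixed multiple of $M$ is Cartier on every member;*
3. *a fixed multiple of $M$ is Cartier near $\operatorname{Nklt}(X,B)$ on every member.*

**Method.** As in [HMX18], [Fil18] and [Bir21], we put birational models of the pairs in one family. We must then prove semiampleness on the generic fibre. This is the step that fails in [BH22] and [HJ25].

Over each centre of $(X,B)$ lies a Calabi–Yau fibration, Kollár's source [Kol16]. Its fibres are not known to be bounded in advance. However, each fibre is built from abelian varieties and a "core" with $H^1(\mathcal O)=0$, and the core deforms in the family. This bounds the rank of the space of periods of the fibre. A monodromy argument in the style of Fujino–Mori [FM00] then gives effective adjunction, and hence many sections of a bounded multiple of $L$ on every centre. These sections turn the problem on the generic fibre into one about ordinary log abundant pairs.

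## 2. Conventions and quoted results

A *stratum* of a dlt pair $(Y,B_Y)$ is an lc centre $S$. Adjunction gives a dlt pair $(S,B_S)$, whose strata are the strata of $Y$ properly contained in $S$. A section of a $\mathbb Q$-divisor $D$ is a rational function $s$ with $\operatorname{div}s+D\ge0$. We use the standard minimal model program (MMP) of [KM98] and [BCHM10], and the following results.

**(Q1)** [Bir21]. The volumes of the normal irreducible members of $\bigcup_v\mathcal M(d,\Phi,p,v)$ satisfy the DCC. For fixed $v$, the coefficients of $B$ lie in a finite set. Moreover, each such member has a birational model $\bar X\dashrightarrow X$ with these properties:

- $(\bar X,\bar B)$ is log smooth, where $\bar B$ is the strict transform of $B$ plus the reduced exceptional divisor;
- $M_W$ descends to a nef divisor $\bar M$ on $\bar X$;
- $\bar X$, $\bar B$ and $\bar M$ have bounded degree with respect to a very ample divisor;
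- $\bar L=K_{\bar X}+\bar B+\bar M$ has volume $v$.

The model comes from Birkar's descent theorem and his Proposition 5.2; see also [HJ25, §3].

**(Q2)** [BZ16, Theorem 1.3]. Let $(V,\Gamma)$ be projective lc, with fixed dimension and coefficients in a fixed DCC set. Let $bN$ be nef and Cartier for a fixed $b$. If $K_V+\Gamma+N$ is big, then a bounded multiple of it defines a birational map.

**(Q3)** [HMX13, Theorem 1.8]. Let $(V,\Delta)\to T$ be a projective log smooth family of lc pairs. Then $\operatorname{vol}(K_{V_t}+\Delta_t)$ is constant. If the pair is klt, $\Delta$ is big over $T$, and $r\Delta$ is integral, then $h^0(r(K_{V_t}+\Delta_t))$ is constant.

**(Q4)** [Amb05, Theorem 0.1]. Let $(F,\Delta)$ be a *klt Calabi–Yau pair*, meaning a connected projective klt pair with $K_F+\Delta\equiv0$. Then $K_F+\Delta\sim_{\mathbb Q}0$. The Albanese map is surjective with connected fibres, and it becomes a product of pairs after a finite étale base change.

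**(Q5)** [EKL95, Theorem 3.1]. Let $L$ be nef on a projective variety. Suppose $L^j\cdot V\ge(j\alpha)^j$ for all $j\ge1$ and all $j$-dimensional subvarieties $V$ not contained in some countable union of proper closed subsets. Then the Seshadri constant of $L$ at a very general point is at least $\alpha$.

**(Q6)** [FKL16, Theorems A and B]. Let $D$ be nef and big on a smooth projective variety, $P$ a prime divisor, and $c>0$. Then $\operatorname{vol}(D-cP)<\operatorname{vol}(D)$. If $\operatorname{vol}(D+cP)=\operatorname{vol}(D)$, then $P\subset\mathbf B_+(D)$.

**(Q7)** A nef divisor is *abundant* if its Iitaka and numerical dimensions agree. On some resolution, it is then $\mathbb Q$-linearly equivalent to the pullback of a nef and big divisor under a contraction [Kaw85, Proposition 2.1]. Now let $(V,\Delta)$ be projective dlt. If $K_V+\Delta\equiv0$, then $K_V+\Delta\sim_{\mathbb Q}0$ [Gon13]. If $K_V+\Delta$ is nef, and abundant on $V$ and on every stratum, then it is semiample [FG14].

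**(Q8)** [Amb03], [Fuj11], [Fuj14]. Intersections of centres of an slc pair are unions of centres. For an lc pair, unions of centres are seminormal, and a centre is normal away from the smaller centres.

**(Q9)** [Fuj16]. Let $(X,B)$ be projective slc, $D$ ample and Cartier, and $aD-(K_X+B)$ ample. Then a multiple of $D$ depending only on $\dim X$ and $a$ is very ample.

## 3. The period rank

Let $(F,\Delta)$ be a klt Calabi–Yau pair. Choose a rational $m$-canonical form $\tau$ with divisor $-m\Delta$. On some smooth connected projective generically finite cover $F^*\to F$, we have $\tau=\omega^m$ for a rational top form $\omega$. The klt condition makes $\omega$ square integrable, hence holomorphic. Put
$$\Pi=\Big\{\int_\gamma\omega:\gamma\in H_{\dim F}(F^*,\mathbb Q)\Big\}\subset\mathbb C,\qquad \rho(F,\Delta)=\dim_{\mathbb Q}\Pi\ge1 .$$

A further cover is surjective on rational homology, so it does not change $\Pi$. Thus $\Pi$ depends only on $\mathbb C(F)$ and $\tau$, up to multiplication by an $m$-th root of unity. The *period rank* $\rho(F,\Delta)$ is therefore invariant under crepant birational maps and crepant finite covers.

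If $h^1(\mathcal O_F)>0$, replace $F$ by a fibre of its Albanese map, and repeat. By (Q4) we end with a klt Calabi–Yau pair $(G,\Delta_G)$ with $h^1(\mathcal O_G)=0$. We call it a *core* of $F$. The cores partition $F$ and all have the same dimension $c(F)$.

We write $q(V)=0$ if a resolution of $V$ has no nonzero holomorphic one-forms. Cores satisfy this, because klt singularities are rational.

**Lemma 3.1.**

1. *If a birational self-map of $F$ multiplies $\tau$ by $\zeta$, then $[\mathbb Q(\zeta):\mathbb Q]\le\rho(F,\Delta)$.*
2. *Every subvariety $V\subset F$ with $q(V)=0$ lies in a core. In particular, $c(F)$ is a birational invariant.*
3. *$\rho(F,\Delta)\le4^{\dim F}\rho(G,\Delta_G)$.*

*Proof.* (1) Multiplication by some $m$-th root of $\zeta$ preserves $\Pi$.

(2) Each successive Albanese map contracts $V$. Hence $c(F)$ is the largest dimension of a subvariety with $q=0$ through a general point.

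(3) An abelian variety of dimension $g$ has period rank at most $\binom{2g}{g}\le4^g$. Apply (Q4) and the Künneth formula at each step. ∎

## 4. Sections on centres

In this section $(X,B+M)$ satisfies the hypotheses of Theorem 1.1, the integer $p$ is even, and $pB$ is integral. The value of $v$ plays no role.

### 4.1. Sources

Let $(Y,B_Y)$ be a $\mathbb Q$-factorial dlt modification of the normalization of $(X,B)$. Let $Z$ be a centre of dimension $k$, with generic point $z$ and normalization $Z^\nu$. Let $\partial Z$ be the union of the centres properly contained in $Z$.

A *source* of $Z$ is a stratum $S$ that is minimal among those with image $Z$. The components of the general fibres of $S\to Z$ are klt Calabi–Yau pairs.

Let $m$ be even, and let $\sigma$ generate $\omega_X^{[m]}(mB)$ at $z$. Fix a nonzero rational top form $\psi$ on $Z$. Write the residue of $\sigma$ on $S$ as $\tau\otimes\psi^m$, where $\tau$ is a relative $m$-canonical form.

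**Lemma 4.1.** *Let $F$ range over the components of the geometric generic fibres of all sources of $Z$. Any two of them are related by a birational map that preserves $\tau$. This holds for any quasi-projective slc pair and any dlt modification.*

*Proof.* Pass to an étale neighbourhood of $z$ in which the components of $X$ are geometrically unibranch at $z$ and all sources have geometrically irreducible generic fibres. For sources over one component of $X$, the statement is [Kol16, Theorem 10 and Proposition 14].

Since $X$ is $S_2$, any two components through $z$ are joined by a chain in which consecutive components share a divisor through $z$. Let $D_1,D_2\subset Y$ be the two strict transforms of such a divisor. They are crepant birational dlt pairs over $X$. The residues of $\sigma$ on them agree, because $m$ is even.

If the first component has a source of $Z$, then $D_1$ contains one, by [Kol16, Theorem 10]. By [Kol16, Paragraph 8], this source is birational over $Z$ to a source in $D_2$. That argument reduces to blowing up a stratum of a simple normal crossing (snc) pair. Such a blow-up is a monomial change of coordinates of determinant $\pm1$, so it preserves the residue. Continue along the chain. ∎

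Let $\rho(Z)$ be the period rank of a component of a very general fibre of a source of $Z$.

For the rest of this section, **assume that $\rho(Z)\le\rho$ for all centres $Z$.** "Bounded" means bounded in terms of $d,p,\rho$. The idea of the next lemma comes from [Fuj01].

**Lemma 4.2.** *There is a bounded multiple $m$ of $p$ such that $m(K_X+B)$ is Cartier at the generic point of every centre.*

*Proof.* Let $l$ be the index of $p(K_X+B)$ at $z$, and let $\tilde X\to X$ be the index-one cover near $z$. There is one point over $z$, and it has the same residue field. A generator $g$ of the Galois group multiplies a generator of $\omega_{\tilde X}^{[p]}(p\tilde B)$ by a primitive $l$-th root of unity $\zeta$.

The normalization of $Y$ in $\tilde X$ is étale over the smooth locus of $Y$. It is therefore an equivariant dlt modification, and its sources are crepant finite covers of those of $Y$.

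Let $\tilde F$ be a component of a very general fibre of one of these sources. Compose $g:\tilde F\to g(\tilde F)$ with the map $g(\tilde F)\dashrightarrow\tilde F$ given by Lemma 4.1. The composite multiplies $\tau$ by $\zeta$. Lemma 3.1(1) gives $[\mathbb Q(\zeta):\mathbb Q]\le\rho$, which bounds $l$. ∎

Choose $\sigma$ to generate $\omega_X^{[m]}(mB)$ at the generic points of all centres, and put $K=\frac1m\operatorname{div}\sigma+B$. After moving $pM$ in its linear equivalence class, neither $K$ nor $M$ has a centre in its support. We represent $L$ by $K+M$.

The divisors $K,M,L$ then pull back to any normal variety that dominates a centre. We denote the pullbacks by the same letters.

### 4.2. Effective adjunction

Fix a source $S$ of $Z$. Choose a chain of strata from a component of $Y$ down to $S$, each a divisor in the preceding one. By (1.1), $E$ has order zero along the first stratum. It therefore restricts to a model of that stratum, and (1.1) persists by adjunction.

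Continuing down the chain, we obtain a resolution $S^*\to S$ and a divisor $E^*\ge0$ on it such that
$$M^*=M-E^*\text{ is nef},\qquad pM^*\text{ is Cartier},\qquad a(Q,S,B_S)\ge\operatorname{ord}_QE^*\ \text{ for all }Q.\tag{4.1}$$

**Proposition 4.3.** *There are a resolution $\mu:Z'\to Z^\nu$ and decompositions on $Z'$*
$$K=K_{Z'}+B'+J,\qquad M=E'+M'$$
*with the following properties.*

1. *$J$ and $M'$ are nef, $E'\ge0$, and $B'+E'$ has coefficients at most $1$. The supports of $L,B',E'$ and the exceptional locus form an snc divisor.*
2. *A bounded multiple of $J$ is integral. The coefficients of $\mu_*B'$ lie in a DCC subset of $[0,1]$ depending only on $d,p$.*
3. *For every multiple $n$ of $m$, the fractional part of $nL$ on $Z^\nu$ is at most $\mu_*B'$.*
4. *If $X$ is normal, the image in $Z^\nu$ of the coefficient-one part of $B'$ is the preimage of $\partial Z$.*

*Proof.* We may assume $k>0$. Let $S\to Z_S\to Z^\nu$ be the Stein factorization.

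*Construction of $J$.* Let $P_1$ be a prime divisor on a model of $Z_S$. Let $t(P_1)$ be the lc threshold of its pullback with respect to $(S,B_S)$, over the generic point of $P_1$. The moduli part is
$$J_1=K-\operatorname{div}\psi-\sum(1-t(P_1))P_1 .$$
By [Amb04, Theorem 0.2], it descends to a nef divisor on some model of $Z_S$.

Consider the function $h=\int_F|\tau|^{2/m}$ on a dense open subset of $Z_S$. On a general disc transversal to $P_1$, with coordinate $x$, we have
$$\operatorname{ord}_{P_1}J_1=\lim_{x\to0}\frac{\log h}{\log|x|^2}.\tag{4.2}$$
To see this, take an snc model whose fibre over the disc's origin is $\sum e_QQ$. The form $\tau^{1/m}\wedge dx/x$ has logarithmic order
$$a(Q,S,B_S)+e_Q(\operatorname{ord}_{P_1}K-\operatorname{ord}_{P_1}\psi-1)$$
along $Q$. Integration in monomial coordinates shows that the limit is the minimum of these orders divided by $e_Q$ (see [BJ17]). Since $t(P_1)=\min a(Q,S,B_S)/e_Q$, this is (4.2).

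By flattening, choose $Z'$ so that its normalization $\pi:Z_1\to Z'$ in $\mathbb C(Z_S)$ dominates the model on which $J_1$ descends. By Lemma 4.1, $h$ is the pullback of a function on an open subset of $Z$. So (4.2) gives $J_1=\pi^*J$ for a divisor $J$ on $Z'$, and $J$ is nef.

Put $K_{Z'}=\operatorname{div}\psi$ and $B'=K-K_{Z'}-J$. If $P_1$ lies over $P$ with ramification index $e$, the Hurwitz formula gives
$$\operatorname{ord}_PB'=1-t(P_1)/e.\tag{4.3}$$

*Construction of $E'$, and proof of (1).* The effective divisor $E^*$ is anti-nef over $Z$, so it is vertical. On an equidimensional model over a smooth model of $Z_S$, Zariski's lemma shows that it is the pullback of an effective divisor $E_1$. We may assume that $Z_1$ dominates this model too.

By (4.1), $M-E_1$ is nef and $\operatorname{ord}_{P_1}E_1\le t(P_1)$ for every $P_1$. Put $E'=\pi_*E_1/\deg\pi$. Then $M'=M-E'$ is nef, and (4.3) shows that $B'+E'$ has coefficients at most $1$. Both $J$ and $E'$ pull back under further blow-ups of $Z'$, so we can arrange the snc condition.

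*Proof of (2).* For a divisor $P$ on $Z^\nu$, the number $t(P_1)\in[0,1]$ is an lc threshold on $S$ of an integral divisor. The coefficients of $B_S$ lie in a fixed DCC set. So the statement about $\mu_*B'$ follows from (4.3) and the ACC for lc thresholds [HMX14].

Over a dense open subset $Z^0\subset Z$, choose a smooth projective family of covers of the fibres of $S$ on which $\tau=\omega^m$. Over a small ball, choose a connected component of this family. Let $\mathcal P$ be the $\mathbb Q$-span of the holomorphic functions $\xi\int_\gamma\omega$, where $\xi^m=1$ and $\gamma$ is a flat rational homology class.

By Lemma 4.1, $\mathcal P$ does not depend on the component. It is therefore a $\mathbb Q$-local system on $Z^0$. Evaluation at a very general point is injective on $\mathcal P$, so its rank is at most $m\rho$.

After a finite cover, $\mathcal P$ is a quotient of a sum of Gauss–Manin local systems. Hence its local monodromy is quasi-unipotent and its sections have moderate growth. As the rank is bounded, the $b$-th power of the monodromy around any $P$ is unipotent for one bounded $b$.

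Put $x=y^b$ on a general disc transversal to $P$. Each period is then a polynomial in $\log y$ with meromorphic coefficients. The function $h$ is a Hermitian form in the periods, with constant coefficients. So for real $y\to0^+$ we have $h\sim c\,y^j|\log y|^{j'}$ with $j\in\mathbb Z$. By (4.2), $2bJ$ is integral.

*Proof of (3).* Let $P$ be a prime divisor on $Z^\nu$, and put $x=\operatorname{ord}_P(nL)$. Choose a prime divisor $Q\subset S$ over $P$, with multiplicity $e_Q$.

The pullback of $nL$ to $Y$ is integral. Take its index-one cover near the generic point of $Q$. As in Lemma 4.2, this cover is dlt. Choose a stratum $\tilde S$ over $S$ and a divisor $\tilde Q\subset\tilde S$ over $Q$, with ramification index $l$. Then $le_Qx\in\mathbb Z$. Also
$$l\,a(Q,S,B_S)=a(\tilde Q,\tilde S,B_{\tilde S})\le1,$$
because $B_{\tilde S}\ge0$. By (4.3),
$$1-\operatorname{ord}_PB'\le \frac{a(Q,S,B_S)}{e_Q}\le\frac1{le_Q}\le1-\{x\}.$$

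*Proof of (4).* By (4.3), $P$ has coefficient one exactly when an lc place of $(S,B_S)$ lies over it. Such a $P$ maps into $\partial Z$. Conversely, each component of the preimage of $\partial Z$ is dominated by a stratum of $S$ [Kol16, Corollary 11]. An lc place over that stratum restricts to a divisorial valuation of $\mathbb C(Z)$. We blow up $Z'$ until these finitely many valuations appear. ∎

### 4.3. Positivity on a centre

The denominators of $M'$ are not controlled, so (Q2) does not apply directly to $L$. We first bound the degrees of curves.

**Lemma 4.4.** *There is $\delta=\delta(d,p)>0$ such that $L-\delta M$ is pseudo-effective on $Z^\nu$.*

*Proof.* It suffices to prove this on $S$, which we replace by a small $\mathbb Q$-factorialization. Let $E_S$ and $N$ be the pushforwards of $E^*$ and $M^*$, and put $\Theta=B_S+E_S$. By (4.1), $(S,\Theta+N)$ is generalized lc. The coefficients of $\Theta$ lie in a fixed DCC set [BZ16, Proposition 4.9]. The divisor
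$$D_s=K_S+B_S+s(E_S+N)\sim_{\mathbb Q}K+sM$$
is semiample for rational $s$ close enough to $1$.

Suppose there is a sequence of examples with $D_{s_i}$ not pseudo-effective and $s_i\uparrow1$. A $D_{s_i}$-MMP ends with a Mori fibre space [BZ16, Lemma 4.4]. Over its base, $D_{s_i}$ is anti-ample, and $D_s$ is nef for some $s\in(s_i,1)$. Hence $K_S+\Theta+N$ is ample over the base, while $K_S+s_i(\Theta+N)$ is anti-ample. So $K_S+u_i(\Theta+N)$ is numerically trivial over the base for some $u_i\in(s_i,1)$.

On the Mori fibre space, the pair with $s_i(\Theta+N)$ is generalized lc. By the ACC for generalized lc thresholds [BZ16, Theorem 1.5], so is the pair with $\Theta+N$, for large $i$.

On a general fibre we thus obtain numerically trivial generalized lc pairs. After passing to a subsequence, $u_i$ increases strictly to $1$. Their coefficients lie in a DCC set, but not in a finite set. This contradicts the global ACC [BZ16, Theorem 1.6]. ∎

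**Lemma 4.5.** *There is $c=c(d,p,\rho)>0$ such that $L\cdot C\ge c$ for every curve $C$ through a very general point of $Z^\nu$.*

*Proof.* We have $M\cdot C\ge0$, since $M=E'+M'$. We also have $pM\cdot C\in\mathbb Z$, **because $pM$ is Cartier along $Z$**. If $M\cdot C>0$, Lemma 4.4 gives $L\cdot C\ge\delta/p$.

Suppose $M\cdot C=0$. Then the strict transform of $C$ is disjoint from $E'$. Since $-E'$ is $\mu$-nef, its support is a union of fibres of $\mu$. So $C$ avoids $\mu(E')$.

Let $\Gamma$ have coefficient $1$ along the exceptional divisors and the components of $E'$, and agree with $B'$ elsewhere. Then $(Z',\Gamma)$ is lc and $\Gamma\ge B'+E'$. Choose an integer $t\ge1$, possibly very large, with $tM'$ Cartier. The divisor
$$K_{Z'}+\Gamma+J+tM'\ \ge\ L+(t-1)M'$$
is big. By (Q2) and Proposition 4.3(2), its $m_1$-th multiple defines a birational map, where $m_1$ is bounded independently of $t$.

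Near $C$, the pushforward of this divisor to $Z^\nu$ is $L+(t-1)M$. The birational map is nonconstant on $C$. Hence
$$m_1L\cdot C=m_1(L+(t-1)M)\cdot C\ge1.\qquad∎$$

Choose a rational $\theta\in(0,1)$ such that $L+\theta M$ is ample on $X$. It may depend on $X$. For a positive multiple $n$ of $m$, put
$$\mathcal F_Z(n)=\mu_*\mathcal O_{Z'}\big(\lceil nL-B'-(1-\theta)E'\rceil\big).$$
By Proposition 4.3(3), sections of $\mathcal F_Z(n)$ are sections of $nL$ on $Z^\nu$. The divisor in this definition equals $K_{Z'}+\lceil N_n\rceil$, where
$$N_n=(n-2)L+(L+\theta M)+J+(1-\theta)M'.\tag{4.4}$$
The divisor $N_n$ is nef and big, and its fractional part has snc support.

**Proposition 4.6.** *There are $\epsilon_0>0$ and a multiple $m_0$ of $m$, depending only on $d,p,\rho$, with the following properties. First, $L^k\cdot Z\ge\epsilon_0$. Second, for every positive multiple $n$ of $m_0$, the space $H^0(\mathcal F_Z(n))$ is nonzero and defines a generically finite map.*

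*Proof.* The case $k=0$ is trivial. Otherwise, let $\varepsilon>0$ be the Seshadri constant of $L$ at a very general point of $Z^\nu$.

Suppose $(n-2)\varepsilon>k+1$. By (4.4) and Kawamata–Viehweg vanishing on the blow-up of that point, $H^0(\mathcal F_Z(n))$ separates $1$-jets there. Also $L^k\cdot Z\ge\varepsilon^k$. So it suffices to bound $\varepsilon$ from below, and we may assume $\varepsilon\le1$.

Take the least multiple $n$ of $m$ with $(n-2)\varepsilon>k+1$. Then $n\varepsilon\le k+3+m$. By (Q5) with $\alpha=2\varepsilon$, there is a subvariety $V$ of some dimension $j\ge1$ with $L^j\cdot V<(2j\varepsilon)^j$. We can choose $V$ through a point where Lemma 4.5 applies and where the map defined by $|nL|$ is an immersion.

Cut $V$ by $j-1$ very general members of the moving part of the restricted system. This gives a curve $C$ to which Lemma 4.5 applies, and
$$c\le L\cdot C\le n^{j-1}L^j\cdot V\le(k+3+m)^{j-1}(2j)^j\,\varepsilon .\qquad∎$$

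### 4.4. Lifting sections

**Proposition 4.7.** *Suppose $X$ is normal and $n$ is a positive multiple of $m$.*

1. *$\mathcal F_Z(n)$ is the sheaf of sections of $nL$ on $Z^\nu$ whose divisor of zeros contains the preimage of $\partial Z$.*
2. *Every global section of $\mathcal F_Z(n)$ extends to a section of $nL$ on $X$.*

*Proof.* (1) A function $s$ lies in $\mathcal F_Z(n)$ exactly when, for every prime divisor $P$ on $Z'$,
$$\operatorname{ord}_P(\operatorname{div}s+nL)>\operatorname{ord}_P(B'+(1-\theta)E')-1 .$$
By Proposition 4.3(1), the right side is zero if $\operatorname{ord}_PB'=1$, and negative otherwise. Now use parts (3) and (4) of that proposition.

(2) Define $\mathcal F_X(n)$ in the same way. Use a log resolution, the crepant pullback $B'$ of $B$, and $E'=E$, so that $J\sim_{\mathbb Q}0$. Then (1) and (4.4) also hold for $X$. By Kawamata–Viehweg vanishing, $H^1(\mathcal F_V(n))=0$ whenever $V$ is $X$ or a centre.

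Order the centres $V_1,\dots,V_r$ by nondecreasing dimension. Let $\mathcal I_j\subset\mathcal O_X(nL)$ consist of the sections that vanish on $V_1,\dots,V_j$. Thus $\mathcal I_r=\mathcal F_X(n)$. Pushing sheaves forward to $X$, we claim that
$$0\to\mathcal I_j\to\mathcal I_{j-1}\to\mathcal F_{V_j}(n)\to0$$
is exact.

Only surjectivity needs proof, and this is local. The index-one cover of $nL$ is étale at the generic points of all centres, and its centres are the components of their preimages. So we may construct the lift on this cover and then average over the Galois group.

On the cover, a local section of $\mathcal F_{V_j}(n)$ becomes a regular function on the normalization of the preimage of $V_j$. It vanishes over $\partial V_j$. Extend it by zero over $V_1,\dots,V_{j-1}$. By (Q8), the result is constant on the fibres of the normalization of the union, and the union is seminormal. So the function is regular on the union, and it lifts to the ambient variety. This proves the claim.

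Descending induction now gives $H^1(\mathcal I_j)=0$ for all $j$, and (2) follows. ∎

## 5. The normal case

**Theorem 5.1.** *There is $n=n(d,\Phi,p,v)$ such that the following hold for every normal irreducible $X$ satisfying the hypotheses of Theorem 1.1:*

- *$nL$ is very ample, $nM$ is Cartier, and $nL+M$ is ample;*
- *every centre $Z$ has $\rho(Z)\le n$ and $L^{\dim Z}\cdot Z\le n$.*

If the conclusion holds for $n$, it holds for all multiples of $n$. So suppose that $(X_i,B_i+M_i)$, for $i\ge0$, violates it for $n=i!$. We may pass to subsequences freely. By (Q1), we may enlarge $p$ so that it is even and all $pB_i$ are integral.

### Step 1. A family of log smooth models

Take the models $\bar X_i$ of (Q1), and let $\alpha,\beta$ be the maps from a common resolution to $\bar X_i$ and $X_i$. By the negativity lemma,
$$\alpha^*\bar L_i=\beta^*L_i+R,\qquad R\ge0.\tag{5.1}$$
Adding $R$ and any effective $\alpha$-exceptional divisor to $\beta^*L_i$ leaves the volume equal to $v$. By (Q6), all these divisors are $\beta$-exceptional. In particular, $\bar X_i\dashrightarrow X_i$ is a birational contraction.

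If $H$ is the very ample divisor in (Q1), then $K_{\bar X_i}+(d+2)H+p\bar M_i$ is very ample of bounded degree. So the line bundles $p\bar M_i$ are bounded too.

After passing to a subsequence, we therefore have a projective log smooth family $(\bar X,\bar B)\to T$ over a smooth affine variety, a Cartier divisor $p\bar M$ on $\bar X$, and points $t_i\in T$. The fibre over $t_i$ is $(\bar X_i,\bar B_i)$, and $p\bar M$ restricts to $p\bar M_i$ up to linear equivalence. By base change and Noetherian induction, we may assume that:

- all strata have irreducible fibres;
- every nonempty open subset of $T$ contains almost all $t_i$.

A subscript $i$ on a family denotes its fibre over $t_i$. Put $\bar L=K_{\bar X}+\bar B+\bar M$, and fix an ample divisor $A$ on $\bar X$.

### Step 2. Models of the individual fibres

Choose a rational $\delta_i\in(0,1)$ with $L_i-\delta_iM_i$ ample. Then $X_i$ is the ample model of $\bar L_i-\delta_i\bar M_i$. A suitable generalized dlt modification of $X_i$ is a minimal model in the sense of Birkar–Shokurov. Hence the MMP for this divisor with scaling of $A_i$ terminates [HL22, Theorem 4.1]. We obtain
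$$\bar X_i\dashrightarrow Y_i'\xrightarrow{q_i}X_i.$$

Every $q_i$-exceptional divisor $P$ satisfies $a(P,X_i,B_i)=(1-\delta_i)\operatorname{ord}_PE$. By (1.1), both sides vanish. Thus $Y_i'$ is a $\mathbb Q$-factorial dlt modification of $(X_i,B_i)$, and the transform of $\bar M_i$ is $q_i^*M_i$.

The strata of $Y_i'$ are the transforms $S_i'$ of those $\bar S_i$ at whose generic points the MMP is an isomorphism. After passing to a subsequence and renumbering, the following data are independent of $i$:

- the set $\mathcal S$ of strata $\bar S$ that survive in this way;
- the dimension $k(\bar S)$ of $q_i(S_i')$, and hence which $S_i'$ are sources;
- for each source, the dimension $c(\bar S)$ of the cores of its very general fibres.

### Step 3. A model of the family

**Lemma 5.2.** *After shrinking $T$ around $t_0$, there is a birational contraction $\bar X\dashrightarrow Y$ over $T$, with $Y$ $\mathbb Q$-factorial and projective over $T$, that has the following properties. Here $B_Y,M_Y,L_Y$ denote pushforwards.*

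(a) *$(Y,B_Y)$ is dlt, and its strata are the transforms $S$ of the $\bar S\in\mathcal S$. Both $Y$ and the strata are flat over $T$. The fibre $(Y_0,B_{Y_0})$ is dlt with strata $S_0$. The map is an isomorphism at the generic points of $\bar X_0$ and of these $\bar S_0$.*

(b) *The induced map $g:Y_0\to X_0$ is a morphism. On $Y_0$ we have $K_Y+B_Y\sim_{\mathbb Q}g^*(K_{X_0}+B_0)$ and $M_Y\sim_{\mathbb Q}g^*M_0$.*

(c) *For almost all $i$, the map $Y_i\dashrightarrow Y_i'$ is an isomorphism in codimension one and at the generic points of all strata. In particular, $H^0(Y_i,nL_Y)=H^0(X_i,nL_i)$ when $p\mid n$.*

(d) *On the generic fibre, $L_Y\pm\epsilon M_Y$ is nef for small $\epsilon\ge0$, and $L_Y^d=v$. The pullback of $L_Y$ to the generic fibre of $\bar X$ is at most $\bar L$.*

*Proof.* Put $D(\delta,\epsilon)=\bar L-\delta\bar M+\epsilon A$. Since $Y_0'$ was obtained by scaling of $A_0$, there is a nonempty open set $\Omega$ of parameters, with $\delta$ near $\delta_0$ and $\epsilon>0$ small, for which:

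- all steps of $\bar X_0\dashrightarrow Y_0'$ are $D(\delta,\epsilon)$-negative;
- $Y_0'$ is a good minimal model of $D(\delta,\epsilon)_0$;
- the ample model $\tilde Y_0$ is independent of the parameter and maps to $X_0$.

Indeed, on $Y_0'$ this divisor is a positive multiple of one fixed nef divisor plus the pullback of an ample divisor from $X_0$.

Choose $(\delta,\epsilon)\in\Omega$ with $1,\delta,\epsilon$ linearly independent over $\mathbb Q$. After shrinking $T$, the divisor $(1-\delta)\bar M+\epsilon A$ is ample. Let $\Lambda$ be a general effective divisor with small coefficients in its $\mathbb R$-linear equivalence class. Let $\Xi$ be the pullback of the coordinate hyperplanes at $t_0$. We may assume that $(\bar X,\bar B+\Lambda+\Xi)$ is log smooth.

By [BCHM10], an MMP for this pair over $T$ ends with a good minimal model $Y$. Let $Y\to\tilde Y$ be the ample model. This morphism is birational by (Q3).

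By linear independence, the transforms of $\bar L$, $\bar M$ and $A$ are each numerically trivial over $\tilde Y$. They descend to $\tilde Y$ by the basepoint-free theorem. So the same MMP and the same ample model work for all nearby parameters.

Let $D$ correspond to a nearby rational parameter. Near $t_0$, it is $\mathbb Q$-linearly equivalent to the log canonical divisor of a log smooth klt family with big boundary. By (Q3), the map
$$H^0(\bar X,lD)\to H^0(\bar X_0,lD_0)\tag{5.2}$$
is surjective for divisible $l$. So the stable base loci satisfy $\mathbf B(D)\cap\bar X_0=\mathbf B(D_0)$. The loci $\mathbf B(D)$ and $\mathbf B(D_0)$ are exactly those modified by the MMPs leading to $Y$ and to $Y_0'$.

(a) The pair $(Y,B_Y+\Xi)$ is dlt. Its strata are the transforms of the strata of $(\bar X,\bar B+\Xi)$ not contained in $\mathbf B(D)$. If $\bar S\in\mathcal S$, then $\bar S_0$ is not contained in $\mathbf B(D)$, so neither is $\bar S$.

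Conversely, suppose $\bar S$ survives, with transform $S$. The components of $S_0$ are strata of $(Y,B_Y+\Xi)$ of the same dimension as $\bar S_0$. So $S_0$ is the transform of $\bar S_0$, and $\bar S\in\mathcal S$. The same argument applies to $\bar X$ itself. Flatness near $t_0$ follows because dlt varieties are Cohen–Macaulay. The rest is adjunction.

(b) By (5.2), the morphism $Y\to\tilde Y$ restricts to a morphism $Y_0\to\tilde Y_0$. Under it, $D$ is the pullback of the corresponding divisor on $\tilde Y_0$. Take linear combinations over three affinely independent rational parameters.

(c) Let $P_j$ be the components of $\lfloor\bar B\rfloor$ not in $\mathcal S$. They are contracted on $Y$, and their fibres are exactly the divisors contracted by $\bar X_i\dashrightarrow Y_i'$.

Let $Q$ be any horizontal prime divisor contracted on $Y$. Then $Q_0\subset\mathbf B(D_0)$, so $Q_0=\sum c_j(P_j)_0$. On the generic fibre, $Q-\sum c_jP_j$ is numerically trivial and exceptional over $Y$. It is zero by the negativity lemma. Thus $Q$ is one of the $P_j$, and (c) follows.

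(d) Nefness and $L_Y^d=v$ hold on $Y_0$ by (b), and they pass to the generic fibre. Apply (Q3) to $\bar L+\epsilon A$ and let $\epsilon\to0$. This shows that $\bar L$ has volume $v$ on the generic fibre.

Suppose the last assertion fails along a divisor $P$. Then, on a common resolution, all sections of multiples of $\bar L$ are sections of the same multiples of $L_Y-cP$, for a fixed $c>0$. This contradicts (Q6). ∎

We do not know yet that $L_Y$ is nef on the fibres $Y_i$ with $i>0$, and we will not assume it.

### Step 4. The period ranks are bounded

Let $\bar S\in\mathcal S$ correspond to a source. By (a) and (b), a component $F_0$ of a very general fibre of $g|_{S_0}$ is a klt Calabi–Yau pair, disjoint from $\lfloor B_S\rfloor$. Let $G_0$ be a core of $F_0$. By Lemma 3.1(2), $\dim G_0=c(\bar S)$.

The inclusion $G_0\subset S$ is a composite of inclusions of connected components of fibres of flat morphisms to smooth varieties. It is therefore a regular embedding, and its normal bundle $\mathcal N$ is an iterated extension of trivial bundles. Since $H^1(\mathcal O_{G_0})=0$, the bundle $\mathcal N$ is trivial and $H^1(\mathcal N)=0$.

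So the Hilbert scheme of $S$ is smooth at $[G_0]$. The evaluation map $\mathcal G\to S$ from the universal family is an isomorphism on $G_0$ and on its normal bundle. Hence it is étale along $G_0$.

Shrink the base of $\mathcal G$ to a suitable dense open subset of the component through $[G_0]$. Then $\mathcal G\to S$ is étale, and its members $(G,B_G)$ have these properties:

- they are klt Calabi–Yau pairs of dimension $c(\bar S)$, contained in fibres over $T$;
- $q(G)=0$;
- $K_Y+B_Y$ and $M_Y$ are numerically trivial on $G$;
- $\rho(G,B_G)\le b$ for a fixed $b$.

For the last property, spread out the cover $F^*$ of Section 3 from the geometric generic member. Take $b$ to be its middle Betti number.

For almost all $i$, these members cover a dense open subset of $S_i$. Take a common resolution of $Y_i$ and $Y_i'$ that is an isomorphism at the generic point of $S_i$. Let $R_s$ be the pullback of $K_Y+B_Y+sM_Y$ minus the pullback of $K_{X_i}+B_i+sM_i$.

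For $s$ near $1$, the divisor on $X_i$ is ample. So $R_s\ge0$ by (c) and the negativity lemma. Its support does not contain the transform of $S_i$.

Restrict to the transform of a general $G\subset S_i$. There, the sum of the effective divisor $R_s$ and the nef pullback from $X_i$ is numerically trivial. Hence $G$ maps to a point of $X_i$, and $R_s$ restricts to zero. Since $R_s$ is affine in $s$, the divisor $R_0$ also restricts to zero.

Choose $G$ through a very general point. Its transform $G'\subset S_i'$ lies in a very general fibre of $S_i'\to q_i(S_i')$. It has $q(G')=0$ and dimension $c(\bar S)$, so it is a core by Lemma 3.1(2). As $R_0$ restricts to zero, adjunction shows that $(G,B_G)$ is crepant birational to this core. Lemma 3.1(3) gives
$$\rho(q_i(S_i'))\le4^db .$$

Every centre has a source, and $\mathcal S$ is finite. Thus **Section 4 applies to almost all $X_i$ with one value of $\rho$.** Fix $m_0$ as in Proposition 4.6, divisible enough that $m_0L_Y$ is Cartier.

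### Step 5. Abundance on the strata

Let $S$ be any stratum of $Y$, and put $k=k(\bar S)$. By Propositions 4.6 and 4.7 and by (c), the system $|m_0L_Y|$ on $Y_i$ maps $S_i$ rationally onto a variety of dimension $k$, for almost all $i$. The same then holds on the generic fibre.

By (b) and flatness, $L_Y$ has numerical dimension $k$ on the generic fibre of $S$. Hence it is nef and abundant there.

The finite part of the Stein factorization of $S_i'\to q_i(S_i')$ has degree at most the number of components of a general fibre of this rational map. These maps form an algebraic family. So the degree is at most a constant $e_0$.

### Step 6. Specializing sections

**Lemma 5.3.** *Let $l$ be a positive multiple of $m_0$, and let $s\ne0$ be a section of $lL_Y$ on the generic fibre of a stratum $S$. For almost all $i$, its specialization $s_i$ is a regular section of $lq_i^*L_i$ on $S_i'$.*

*Proof.* Work first on the generic fibre. By Fujita vanishing, there is a very ample $H$ on $Y$ with $H^1(\mathcal I_S(jlL_Y+H))=0$ for all $j\ge0$. Let $a$ be a section of $H$ that is nonzero on $S$. Then every $s^ja$ extends from $S$ to $Y$.

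Multiply $a$ by a fixed section that is nonzero on $\bar S$. By (d), we may then regard these extensions as sections of $jl\bar L+A'$ on the generic fibre of $\bar X$. Here $A'$ is a fixed divisor. We take it so ample that $A'+\lfloor\bar B\rfloor$ plus any nef Cartier divisor on a fibre is very ample and has no higher cohomology. Discard the finitely many $i$ for which $s$ or $a$ does not specialize to a nonzero section on $S_i$.

Fix $i$ and $r=jl>d+1$. Take a general $\Lambda\in|r\bar M+A'+\lfloor\bar B\rfloor|$ near $t_i$. Then
$$r\bar L+A'\sim r(K_{\bar X}+\Delta),\qquad\Delta=\bar B-\tfrac1r\lfloor\bar B\rfloor+\tfrac1r\Lambda ,$$
and $(\bar X,\Delta)$ is a log smooth klt family near $t_i$, with big boundary. The same holds after blowing up $\bar S$ and subtracting $1/r$ times the exceptional divisor from the crepant boundary. (If $\bar S$ is a divisor, subtract $\bar S/r$.)

By (Q3), both $h^0(\bar X_t,r\bar L+A')$ and $h^0(\bar X_t,\mathcal I_{\bar S_t}(r\bar L+A'))$ are constant near $t_i$. So the restriction map to $\bar S_t$ has constant rank. The section $s^ja$ lies in its image on the generic fibre, and linear dependence is a closed condition. Hence $s_i^ja_i$ extends to a section of $jl\bar L_i+A_i'$ on $\bar X_i$.

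Now use (5.1), on a resolution that also dominates $Y_i'$ and is an isomorphism at the generic point of $\bar S_i$. The divisor $R$ is $\beta$-exceptional and does not contain the transform of $\bar S_i$. The sheaves $\beta_*\mathcal O(\alpha^*A_i'+\lfloor cR\rfloor)$ form an increasing chain inside one coherent sheaf. So they stabilize at some $c=c_0$.

For divisible $j$, the projection formula then shows that our extension is a section of
$$jl\beta^*L_i+\alpha^*A_i'+c_0R .$$
Restrict to the transform of $\bar S_i$, divide the resulting inequality of divisors by $j$, and let $j\to\infty$. ∎

### Step 7. Divisors with mild singularities

From now on, $Y_\eta$ denotes the geometric generic fibre. Its base field is isomorphic to $\mathbb C$.

**Lemma 5.4.** *For every rational $\lambda>0$, there is an effective $\Theta\sim_{\mathbb Q}\lambda L_Y$ on $Y_\eta$ such that $(Y_\eta,B_Y+\Theta)$ is dlt and has the same strata as $(Y_\eta,B_Y)$.*

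*Proof.* Let $S$ be $Y$ or a stratum. Call an effective divisor, or a rational power of a nonzero ideal, on a fibre of $S$ *mild* if adding it to $B_S$ gives a pair that is klt away from $\lfloor B_S\rfloor$. Let $\mathfrak b_n$ be the base ideal of $|nL_Y|$.

*Claim.* For sufficiently divisible $n$, the restriction of $\mathfrak b_n^{\lambda/n}$ to $S_\eta$ is mild.

By Step 5, (d) and (Q7), on a resolution of $S_\eta$ the divisor $L_Y$ is the pullback of a nef and big divisor. So it is $\mathbb Q$-linearly equivalent to a semiample divisor plus an arbitrarily small multiple of a fixed effective divisor. Hence, for large divisible $l$, a general section $s$ of $lL_Y$ on the generic fibre of $S$ has $\frac{2\lambda}{l}(s=0)$ mild. This proves the claim for $S=Y$.

Now let $S$ be a stratum, and put $Z=q_i(S_i')$. By Proposition 4.6, choose $0\ne u\in H^0(\mathcal F_Z(m_0))$. By Proposition 4.7 and (c), it extends to a section of $m_0L_Y$ on $Y_i$.

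On a simultaneous log resolution of the $S_i$, the divisors $(u=0)$ have bounded degree, and hence bounded multiplicities. So we may choose $l$, independently of $i$, such that $\frac{2\lambda}{l}(u=0)$ is also mild. By convexity,
$$\tfrac{\lambda}{l+m_0}(us_i=0)\ \text{ is mild on }S_i\text{ for almost all }i.\tag{5.3}$$

By Lemma 5.3, $s_i$ is a section of $lL_i$ on the Stein factorization of $S_i'\to Z$. This is a finite cover of $Z^\nu$ of degree $e\le e_0$. The characteristic polynomial of $s_i$ has coefficients $a_j\in H^0(Z^\nu,jlL_i)$.

By Proposition 4.7, $b_j=u^ja_j$ lies in $H^0(\mathcal F_Z(j(l+m_0)))$ and extends to $X_i$. By (c), it extends to $Y_i$. On $S_i$ we have
$$(us_i)^e+b_1(us_i)^{e-1}+\dots+b_e=0 .$$
For every divisorial valuation $w$ of $S_i$, this gives $w(us_i)\ge\min_jw(b_j)/j$. With $n=e_0!\,(l+m_0)$, we obtain
$$\frac{w(\mathfrak b_n|_{S_i})}{n}\le\frac{w(us_i)}{l+m_0}.$$

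By (5.3), $\mathfrak b_n^{\lambda/n}$ is mild on $S_i$ for almost all $i$. The integer $n$ does not depend on $i$. The base ideal and a log resolution of it commute with restriction to general fibres. So mildness passes to $S_\eta$. It also passes to multiples of $n$, which proves the claim.

Choose $n>\lambda$ that works for all $S$. Let $\Theta=\frac\lambda nD$ for a general $D\in|nL_Y|$ on $Y_\eta$. Then $\Theta$ is mild on every $S_\eta$.

Every point of $Y_\eta$ lies in $S_\eta\setminus\lfloor B_S\rfloor$ for some $S$. Repeated inversion of adjunction [Kaw07] shows that $(Y_\eta,B_Y+\Theta)$ is lc. Finally, apply this with $2\lambda$ in place of $\lambda$ and halve $\Theta$. Then no new lc places occur. ∎

### Step 8. Semiampleness

Work on $Y_\eta$, and put
$$P_\lambda=K_Y+B_Y+\lambda L_Y=(\lambda+1)L_Y-M_Y .$$
By (d), for large $\lambda$ both $P_\lambda-L_Y$ and $(2\lambda+2)L_Y-P_\lambda$ are nef. So $P_\lambda$ is nef and big. It is trivial on the same curves as $L_Y$, and it has the same numerical dimension as $L_Y$ on each stratum.

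We show that $P_\lambda$ is abundant on each stratum $S_\eta$ for large $\lambda$. By Step 5 and (Q7), there are a resolution $S^*\to S_\eta$ and a contraction $h:S^*\to V$ with $L_Y\sim_{\mathbb Q}h^*L_V$, where $L_V$ is nef and big.

The fibres of $S^*\to S_\eta$ are connected and $L_Y$-trivial. So any such fibre that meets $h^{-1}(V\setminus\mathbf B_+(L_V))$ is contracted by $h$. Thus $h$ descends to a proper fibration on an open subset of $S_\eta$.

On its general fibre $F$, we have $L_Y\equiv0$, and hence $M_Y\equiv0$ by (d). So $K_F+B_F\sim_{\mathbb Q}0$ by (Q7). Therefore some multiple of $K_S+B_S$ has nonzero direct image under $h$. As $L_V$ is big, $P_{\lambda-1}|_{S_\eta}$ is $\mathbb Q$-linearly equivalent to an effective divisor for large $\lambda$. This gives $\kappa(P_\lambda|_{S_\eta})\ge\kappa(L_Y|_{S_\eta})$, so $P_\lambda|_{S_\eta}$ is abundant.

By Lemma 5.4 and (Q7), $P_\lambda$ and $P_{\lambda+1}$ are semiample for large $\lambda$. They define the same birational contraction. So $L_Y$ and $M_Y$ both descend to its target, and $L_Y$ becomes ample there.

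Spread this out over an open subset of $T$. We obtain a morphism $Y\to\mathcal X$ and an integer $n$ such that $nL_Y$ and $nM_Y$ are pullbacks of line bundles. We may assume that on $\mathcal X$ the divisor $nL$ is relatively very ample and $nL+M$ is relatively ample. For almost all $i$, (c) gives
$$\mathcal X_i=\operatorname{Proj}\bigoplus_j H^0(Y_i,jnL_Y)=X_i .$$

So $nL_i$ is very ample, $nM_i$ is Cartier, and $nL_i+M_i$ is ample. The centres of $X_i$ are the images of the $S_i$, so they have bounded degree. Their period ranks are bounded by Step 4. This contradicts the choice of the sequence and proves Theorem 5.1. ∎

## 6. The semi-log canonical case

*Proof of Theorem 1.1.* The volumes of the components of the normalization $X^\nu$ are positive, lie in a DCC set by (Q1), and sum to $v$. They therefore lie in a finite set. So one integer $n$ satisfies Theorem 5.1 on all components. We may enlarge $p$ so that it is even and divisible by $n$. Then $pB$ is integral.

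The divisor $pM$ is now Cartier on $X$. Near $\operatorname{Nklt}(X,B)$ this is the hypothesis, and elsewhere $X$ is normal. Moreover,
$$(n+1)L-(K_X+B)=nL+M$$
is ample. By (Q9), it remains to bound the Cartier index of $L$ on $X$.

Section 4 applies to $X$ with $\rho=n$. Let $m$ and $\epsilon_0$ be as in Lemma 4.2 and Proposition 4.6. If a centre $Z_1$ of $X^\nu$ maps onto a $k$-dimensional centre $Z$ of $X$, then
$$\deg(Z_1/Z)=\frac{L^k\cdot Z_1}{L^k\cdot Z}\le\frac n{\epsilon_0}.\tag{6.1}$$
This bound persists after étale localization.

The divisor $mL$ is Cartier on $X^\nu$ and at the generic point of each centre. Let $l$ be its index at a point $x$. We may assume $x\in\operatorname{Nklt}(X,B)$. Let $\pi:\tilde X\to X$ be the index-one cover near $x$. It is slc, it has one point $\tilde x$ over $x$, and it is étale at the generic points of the centres.

After étale localization at $x$, the normalization $X^\nu\to X$ factors through $\tilde X$. Indeed, $mL$ is trivial on $X^\nu$ over a neighbourhood of $x$, and units acquire $l$-th roots.

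Let $Z$ be a minimal centre through $x$ in this neighbourhood. Every component of $\pi^{-1}(Z)$ is a minimal centre through $\tilde x$. By (Q8), there is only one such centre. So $\pi^{-1}(Z)$ is irreducible, of degree $l$ over $Z$.

A centre $Z_1$ of $X^\nu$ over $Z$ dominates $\pi^{-1}(Z)$. By (6.1), $l\le n/\epsilon_0$. Thus a bounded multiple of $L$ is Cartier. ∎

*Proof of Corollary 1.3.* The implication (2)⇒(3) is trivial, and (3)⇒(1) is Theorem 1.1.

Assume (1), with $nL$ very ample. On the normalization, both $M$ and $K_{X^\nu}+(d+1)nL$ are pseudo-effective. So $B$ has bounded degree. Its coefficients lie in a finite set, by (Q1).

Take a general $H\in|(2d+1)nL|$. Then $(X,B+H)$ is slc and lies in a bounded family. By the bound on lengths of extremal rays, $K_X+B+H$ is ample. By (Q3), applied to log resolutions in families, its volume takes only finitely many values.

Theorem 1.1 with zero nef part now bounds the index of $K_X+B+H$. This bounds the index of $M=L-(K_X+B)$. ∎
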